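\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,times,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\bfX}{\mathbf{X}}
\newcommand{\bfY}{\mathbf{Y}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\Q}{\mathscr{Q}}
\newcommand{\R}{\mathscr{R}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\W}{\mathscr{W}}
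\newcommand{\eps}{\varepsilon}
\newcommand{\indep}{\perp\!\!\!\perp}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The lattice of factors determines\\ a positive entropy system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The factors of a measure preserving system are ordered by inclusion, and weak Pinsker filtrations are particular chains in this ordered set. We prove that the ordered set itself is a complete invariant of ergodic systems of positive entropy, up to time reversal. More precisely, every order isomorphism between the lattices of factors of two such systems is induced by an isomorphism from the first system onto the second or onto its inverse. Nothing but inclusion is assumed to be preserved. In particular, Bernoulli shifts of different entropies have different lattices of factors, and a system of finite entropy is determined, up to time reversal, by its entropy and by the lattice lying below any non-deterministic level of a weak Pinsker filtration. The proof rests on Austin's weak Pinsker theorem, which we use to read independence from the order.
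\end{abstract}

\tableofcontents

\section{Introduction}

Much of entropy theory is a study of factors. Pinsker singled out the largest factor of entropy zero, and Sinaï showed that every ergodic system of positive entropy has Bernoulli factors. Ornstein then proved that entropy classifies Bernoulli shifts \cite{Orn70a,Orn70b}, and that all their factors are Bernoulli \cite{Orn70c}. At that point one could hope to describe any system of positive entropy by a few distinguished factors.

The examples of the 1970s ended that hope. Ornstein and Shields built uncountably many K-systems with the same entropy, and found K-systems that are not isomorphic to their inverses \cite{OS}. Even inside a Bernoulli shift, factors can sit in unexpected ways \cite{Orn75}. More recently, Gerber and Kunde proved that isomorphism of K-systems is not a Borel relation \cite{GK}, so that no simple invariant can classify them.

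One general structure theorem did survive. Thouvenot asked in \cite{Tho77} whether every ergodic system is the direct product of a Bernoulli shift and a factor of arbitrarily small entropy, and Austin proved that it is \cite{Austin}. The small factor is far from canonical: Kalikow found two such factors with trivial intersection in a non-Bernoulli K-system \cite{Kal}. Benzoni \cite{Ben} iterated Austin's theorem to obtain chains of factors, the \emph{weak Pinsker filtrations}, and studied them in the framework of Lanthier and de la Rue \cite{LR}. He showed that on a Bernoulli shift each of them has a sub-sequence of product type, and he proposed them as a tool for classifying systems of positive entropy.

Behind that proposal lies a basic question: how much of a system is encoded in the way its factors are nested? Since no chain is canonical, we consider all the factors at once. They form a complete lattice $\Lat(\bfX)$, which we regard as a bare ordered set: we forget the entropy of each factor, the dynamics on it, and which factors are independent. In entropy zero, very little is left. For instance, all irrational rotations have the same lattice. Our main result, Theorem \ref{thm:main}, is that in positive entropy nothing is lost except the direction of time:
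\begin{quote}
\emph{Two ergodic systems $\bfX$ and $\bfY$ of positive entropy have isomorphic lattices of factors if and only if $\bfX$ is isomorphic to $\bfY$ or to $\bfY^{-1}$. Moreover, every isomorphism of the lattices comes from an isomorphism of the systems.}
\end{quote}
So entropy, the Bernoulli property, the K property and every finer invariant that ignores time reversal can be read from inclusions between factors. We know of no earlier result of this kind, even for Bernoulli shifts. Its closest relatives belong to other fields: the fundamental theorem of projective geometry, von Neumann's coordinatization of continuous geometries \cite{vN}, and Dye's theorem on lattices of projections \cite{Dye55}. Unlike Dye, we do not assume that any orthogonality is preserved.

Section \ref{sect:lattice} gathers the background and states the theorem. In Section \ref{sect:indep}, we show that the order determines independence. This is where Austin's theorem is essential, because it provides a large supply of involutions commuting with the dynamics. In Section \ref{sect:reconstruction}, we recover the points of the space and the transformation. Section \ref{sect:consequences} gives consequences, in particular for weak Pinsker filtrations, and two open questions.

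\section{The lattice of factors and the reconstruction problem}
\label{sect:lattice}

\subsection{Basic notation}

A \emph{system} $\bfX=(X,\A,\mu,T)$ is an invertible measure preserving transformation of a Lebesgue probability space, and $\bfX^{-1}:=(X,\A,\mu,T^{-1})$. \emph{All systems are ergodic}, and sets and $\sigma$-algebras are taken modulo null sets. We write $AB$ for the intersection of two sets and $A+B$ for their symmetric difference.

A \emph{factor} is a $T$-invariant sub-$\sigma$-algebra $\sP\subset\A$. The corresponding quotient system is $\bfX/\sP$, and its entropy is $h(\sP)$. For $\M\subset\sP$, the relative entropy is $h(\sP\,|\,\M)$; it equals $h(\sP)-h(\M)$ when $h(\sP)<\infty$. The smallest factor containing the sets $A_1,\dots,A_k$ is $\gen{A_1,\dots,A_k}$. Relative independence over $\M$ is written $\indep_\M$. A factor is \emph{Bernoulli} if it is generated by an i.i.d.\ process. We say that $\sP$ is \emph{relatively K over} $\M\subset\sP$ if $\M$ is the only factor $\R$ such that $\M\subset\R\subset\sP$ and $h(\R\,|\,\M)=0$.

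\subsection{Reminders on entropy theory}

We use four published results.

\begin{thm}[Ornstein \cite{Orn70a,Orn70b}]\label{thm:ornstein}
Bernoulli systems with the same entropy, finite or infinite, are isomorphic.
\end{thm}

In particular, a Bernoulli factor of entropy $\eta$ is generated by independent i.i.d.\ processes with any prescribed laws whose entropies add up to $\eta$. There may be countably many of them.

\begin{thm}[Austin {\cite[Theorem A]{Austin}}]\label{thm:austin}
Let $\M\subset\sP$ be factors and $\eps>0$. There are a factor $\W\supset\M$ with $h(\W\,|\,\M)<\eps$ and a Bernoulli factor $\B$ independent of $\W$ such that $\sP=\W\vee\B$.
\end{thm}

Hence, if $h(\M)<h(\bfX)$, some Bernoulli factor of positive entropy is independent of $\M$. It can be taken of infinite entropy if $h(\bfX)=\infty$.

\begin{thm}[Thouvenot \cite{Tho75}]\label{thm:thouvenot}
In a system of finite entropy, let $\B$ be a Bernoulli factor independent of a factor $\M$. Every factor between $\M$ and $\M\vee\B$ is relatively Bernoulli over $\M$, and in particular relatively K over $\M$.
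\end{thm}

\begin{thm}[Krieger \cite{Krieger}; relative version in \cite{KW,Seward}]\label{thm:krieger}
A system of finite entropy has a finite generator. If $\M$ is a non-atomic factor and $h(\A\,|\,\M)<\log 2$, there is a set $C$ such that $\A=\M\vee\gen{C}$.
\end{thm}

\subsection{Markers and coins}

A system of small entropy contains no i.i.d.\ sequence of fair bits, but it does contain fair bits placed at sparse times.

\begin{defi}
A \emph{marker} is a set $E$ with $0<\mu(E)<1$ such that the process $(1_E\circ T^n)_{n\in\bbZ}$ is i.i.d. Let $\sL\supset\gen{E}$ be a factor. Subsets $a_1,\dots,a_k$ of $E$ are \emph{coins on $E$ over $\sL$} if, conditionally on $\sL$, the bits $1_{a_i}(T^nx)$, for $i\le k$ and for the times $n$ such that $T^nx\in E$, are independent and fair. When $\sL$ is not mentioned, it is $\gen{E}$.
\end{defi}

In that case $\gen{E,a_1,\dots,a_k}$ is Bernoulli, of entropy $H(p)+pk\log2$, where $p=\mu(E)$ and $H(p)=-p\log p-(1-p)\log(1-p)$. This tends to $0$ with $p$. So every Bernoulli factor of positive entropy contains markers with coins.

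If $b$ is a coin on $E$ over $\sL$, then $\gen{E,b}\indep_{\gen{E}}\sL$. In finite entropy, $\gen{E,b}$ is relatively K over $\gen E$, because it can be realized between $\gen E$ and the product of $\gen E$ with a Bernoulli shift. Finally, we have the one-time pad property:
\begin{equation}\label{eq:pad}
\text{if } C\in\sL \text{ and } C\subset E,\text{ then } b+C \text{ is a coin on } E \text{ over }\sL .
\end{equation}

\subsection{The reconstruction problem}

Let $\Lat(\bfX)$ be the set of factors of $\bfX$, ordered by inclusion. An \emph{order isomorphism} $\Lambda:\Lat(\bfX)\to\Lat(\bfY)$ is a bijection such that $\sP\subset\Q$ if and only if $\Lambda\sP\subset\Lambda\Q$. It automatically preserves arbitrary joins and intersections. We always write $\bfY=(Y,\A',\nu,S)$ and
$$\sP':=\Lambda\sP .$$
A \emph{flip isomorphism} from $\bfX$ to $\bfY$ is an isomorphism from $\bfX$ onto $\bfY$ or onto $\bfY^{-1}$. It induces an order isomorphism, since $\bfY$ and $\bfY^{-1}$ have the same factors. The reconstruction problem asks for the converse.

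\begin{thm}\label{thm:main}
Let $\bfX$ and $\bfY$ be ergodic systems of positive entropy, finite or infinite. Every order isomorphism $\Lambda:\Lat(\bfX)\to\Lat(\bfY)$ is induced by a flip isomorphism from $\bfX$ to $\bfY$. This flip isomorphism is unique up to composition with a power of $T$.
\end{thm}

The statement fails in entropy zero. The factors of an irrational rotation correspond to the subgroups of its group of eigenvalues, so its lattice is that of the subgroups of $\bbZ$, whatever the angle.

\section{Reading independence from the order}
\label{sect:indep}

\subsection{Irredundant factors}

\begin{defi}
Let $\M\subset\sP\cap\Q$ be factors. We call $\sP$ \emph{irredundant for $\Q$ over $\M$} if there is no factor $\sP_1$ with $\M\subset\sP_1\subsetneq\sP$ and $\sP\subset\sP_1\vee\Q$.
\end{defi}

This property involves only the order. It holds whenever $\sP\indep_\M\Q$. Indeed, if $\M\subset\sP_1\subset\sP\subset\sP_1\vee\Q$, every $f\in L^2(\sP)$ satisfies $f=\bbE[f\,|\,\sP_1\vee\Q]=\bbE[f\,|\,\sP_1]$. The converse is true up to entropy zero.

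\begin{lem}\label{lem:irredundant}
In a system of finite entropy, let $\sP$ be irredundant for $\Q$ over $\M$. There is a factor $\R$ such that $\M\subset\R\subset\sP$, $h(\R\,|\,\M)=0$ and $\sP\indep_\R\Q$.
\end{lem}

\begin{proof}
Let $\mathcal I$ be the set of non-trivial involutions of $\bfX/\sP$ that preserve the measure, commute with $T$ and fix every set of $\M$. Let $\R\subset\sP$ consist of the sets fixed by all of them. It is a factor containing $\M$.

Take $g\in\mathcal I$ and let $\sP_1\subsetneq\sP$ be the factor of $g$-invariant sets. By ergodicity, $g$ has almost no fixed point. So there is a $\sP$-measurable function $e$ with values in $\{\pm1\}$ such that $e\circ g=-e$. We have $e\circ T=ce$, where $c$ is $\sP_1$-measurable with values in $\{\pm1\}$. The function $e\cdot\bbE[e\,|\,\sP_1\vee\Q]$ is therefore $T$-invariant, hence equal to a constant $r$, and
$$\bbE[e\,|\,\sP_1\vee\Q]=re.$$
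If $r\neq0$, then $e$ is $\sP_1\vee\Q$-measurable. Since $e$ and $\sP_1$ generate $\sP$, this contradicts irredundancy. So $r=0$. Every $f\in L^2(\sP)$ with $f\circ g=-f$ is the product of $e$ and a $\sP_1$-measurable function, and is thus orthogonal to $L^2(\Q)$. In other words, $\bbE[u\,|\,\sP]$ is $g$-invariant for every $u\in L^2(\Q)$. This holds for all $g\in\mathcal I$, so $\bbE[u\,|\,\sP]$ is $\R$-measurable, which means that $\sP\indep_\R\Q$.

It remains to bound the entropy of $\R$. We may assume that $h(\sP\,|\,\M)>0$. Take $0<\eps<h(\sP\,|\,\M)$ and write $\sP=\W\vee\B$ as in Theorem \ref{thm:austin}. If $k$ is large, there is a $p$ with $H(p)+pk\log2=h(\B)$ and $H(p)<\eps$. By Theorem \ref{thm:ornstein}, $\B=\gen{E,a_1,\dots,a_k}$ for a marker $E$ of measure $p$ and coins $a_i$ on $E$.

For a non-null subset $C\in\gen E$ of $E$, replacing one coin $a_i$ by $a_i+C$ defines an element of $\mathcal I$ that fixes $\W\vee\gen E$. Let $C$ range over the subsets of $E$ in a countable algebra generating $\gen E$. Almost every marker sequence is aperiodic, so these sets separate its marked times. The corresponding involutions then generate a dense group of translations of the compact group of all coin values. Hence $\R\subset\W\vee\gen E$, and $h(\R\,|\,\M)<2\eps$. As $\eps$ is arbitrarily small, the lemma follows.
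\end{proof}

\begin{cor}\label{cor:additive}
Let $\Lambda:\Lat(\bfX)\to\Lat(\bfY)$ be an order isomorphism, with $h(\bfY)<\infty$. If $\sP\indep\Q$, then $h(\sP'\vee\Q')=h(\sP')+h(\Q')$. In particular, if $(\B_n)_{n\geq1}$ are independent factors of $\bfX$, then $h(\B_n')\to0$.
\end{cor}

\begin{proof}
The factor $\sP'$ is irredundant for $\Q'$ over the trivial factor. So $\sP'$ and $\Q'$ are relatively independent over a factor of entropy zero, and their entropies add. It follows that $\sum_nh(\B_n')\le h(\bfY)$.
\end{proof}

\subsection{Invariance of entropy zero}

To get rid of the factor $\R$, we show that $\Lambda$ preserves relative entropy zero. We hide a factor in the join of two Bernoulli factors, an idea that goes back to Smorodinsky and Thouvenot \cite{ST}.

\begin{lem}\label{lem:zero}
Let $\Lambda:\Lat(\bfX)\to\Lat(\bfY)$ be an order isomorphism, with $h(\bfY)<\infty$.
\begin{enumerate}[label=(\roman*)]
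\item If $\M\subset\sP$ and $h(\M)=h(\sP)<h(\bfX)<\infty$, then $h(\M')=h(\sP')$.
\item If $h(\bfX)=\infty$, then $h(\bfY)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose factors $\B_n=\gen{E_n,a_n}$, $n\geq1$, each generated by a marker and a coin, such that $\sP,\B_1,\B_2,\dots$ are independent. Induce on $E_n$. By Abramov's formula, the trace of $\sP\vee\gen{E_n}$ has entropy zero relative to the trace of $\M\vee\gen{E_n}$. Theorem \ref{thm:krieger} gives a subset $C_n\in\sP\vee\gen{E_n}$ of $E_n$ such that $\sP\subset\M\vee\gen{E_n,C_n}$.

Set $\tilde\B_n:=\gen{E_n,a_n+C_n}$. By \eqref{eq:pad}, $\tilde\B_n$ is independent of $\sP\vee\bigvee_{i\neq n}\B_i$, so the factors $\tilde\B_n$ are independent. Moreover $\sP\subset\M\vee\B_n\vee\tilde\B_n$. Applying $\Lambda$ and Corollary \ref{cor:additive}, we get
$$h(\sP')\le h(\M')+h(\B_n')+h(\tilde\B_n')\xrightarrow[n\to\infty]{}h(\M').$$

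(ii) Let $\sP$ be generated by a stationary process $\zeta$ with values in $\bbZ/k\bbZ$. There are uniform i.i.d.\ processes $\xi^1,\xi^2,\dots$ with values in $\bbZ/k\bbZ$ such that $\zeta,\xi^1,\xi^2,\dots$ are independent. The factors $\B_n:=\sigma(\xi^n)$ are independent, and so are the factors $\tilde\B_n:=\sigma(\xi^n+\zeta)$. Since $\sP\subset\B_n\vee\tilde\B_n$, we get $h(\sP')=0$ as above. Now $\A$ is the join of an increasing sequence of such factors $\sP$. So $\A'$ is the join of an increasing sequence of factors of entropy zero.
\end{proof}

\begin{prop}\label{prop:indep}
Let $\bfX$ and $\bfY$ have finite positive entropy, and let $\Lambda:\Lat(\bfX)\to\Lat(\bfY)$ be an order isomorphism.
\begin{enumerate}[label=(\roman*)]
\item For $\M\subset\sP$, we have $h(\M)=h(\sP)$ if and only if $h(\M')=h(\sP')$.
\item If $\M\subset\sP\cap\Q$, $\sP\indep_\M\Q$ and $\sP$ is relatively K over $\M$, then $\sP'\indep_{\M'}\Q'$.
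\end{enumerate}
\end{prop}

\begin{proof}
(i) Lemma \ref{lem:zero}, applied to $\Lambda$ and $\Lambda^{-1}$ with $\M$ trivial, shows that $h(\sP)=0$ if and only if $h(\sP')=0$. Next, suppose that $h(\M)<h(\bfX)$. Take a factor $\B$ of positive entropy independent of $\M$. Then $h(\B')>0$, so $h(\M')<h(\bfY)$ by Corollary \ref{cor:additive}. By symmetry, $\M$ has full entropy if and only if $\M'$ has. This proves (i) when $\M$ has full entropy, and Lemma \ref{lem:zero} covers the other case.

(ii) The factor $\sP'$ is irredundant for $\Q'$ over $\M'$. Lemma \ref{lem:irredundant} gives a factor $\R'$ between $\M'$ and $\sP'$ such that $h(\R'\,|\,\M')=0$ and $\sP'\indep_{\R'}\Q'$. By (i), $h(\R\,|\,\M)=0$, and therefore $\R=\M$.
\end{proof}

\section{Reconstruction of positive entropy systems}
\label{sect:reconstruction}

We now work with sets rather than points, and let $T$ and $S$ act on sets. A \emph{morphism} between two $\sigma$-algebras, taken modulo null sets, is a map that preserves complements and countable unions. It is not assumed to preserve the measure, nor to commute with the dynamics.

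An \emph{implementation of $\Lambda$ on a factor $\sP$} is a measure preserving bijective morphism $\theta:\sP\to\sP'$ such that $\theta T=S^{\pm1}\theta$ and $\theta(\N)=\N'$ for every factor $\N\subset\sP$. On Lebesgue spaces, isomorphisms of measure algebras come from point maps. So Theorem \ref{thm:main} says that $\Lambda$ has an implementation on $\A$. Its proof goes through the following local version.

\begin{prop}\label{prop:local}
Let $\bfX$ and $\bfY$ have finite positive entropy, and let $\Lambda:\Lat(\bfX)\to\Lat(\bfY)$ be an order isomorphism. Then $\Lambda$ has an implementation on every factor $\sP$ such that $0<h(\sP)<h(\bfX)$.
\end{prop}

\subsection{Splits and swaps}

This subsection involves no dynamics. Let $(\Omega,\lambda)$ be a Lebesgue probability space. A \emph{split} is a pair $x=(x^+,x^-)$ of independent $\sigma$-algebras that together generate the $\sigma$-algebra of $\Omega$. Boolean algebras of such pairs are the subject of Tsirelson's theory of noises \cite{Tsi}. We will encode them by involutions.

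Let $G$ be the group of automorphisms of $(\Omega^2,\lambda^{\otimes2})$, which is a Polish group for the weak topology. Let $\tau\in G$ exchange the two coordinates. A split $x$ identifies $\Omega$ with a product $\Omega^+\times\Omega^-$, and $\Omega^2$ with $(\Omega^+)^2\times(\Omega^-)^2$. Let $G_x^+$ be the closed subgroup of the automorphisms that act only on $(\Omega^+)^2$. Define $G_x^-$ likewise, and let $G_x:=G_x^+G_x^-$ be their direct product. The \emph{swap} of $x$ is the involution $s(x)\in G_x^+$ that exchanges the two copies of $\Omega^+$.

For $g\in G$, define a Markov operator $Q(g)$ on $L^2(\Omega)$ by
$$Q(g)f:=\bbE\big[(f\otimes1)\circ g\ \big|\ \text{first coordinate}\big].$$
The map $Q$ is continuous for the strong operator topology. We have
\begin{equation}\label{eq:Q}
Q(s(x))=\bbE[\,\cdot\,|\,x^-],\qquad Q(\tau s(x))=\bbE[\,\cdot\,|\,x^+],
\end{equation}
so a split is determined by its swap. If $g^\pm\in G_x^\pm$, then on $L^2(\Omega^+)\otimes L^2(\Omega^-)$ we have, for some Markov operators $Q^\pm$,
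\begin{equation}\label{eq:tensor}
Q(g^+)=Q^+\otimes I,\qquad Q(g^-)=I\otimes Q^-,\qquad Q(g^+g^-)=Q^+\otimes Q^-.
\end{equation}

\begin{lem}\label{lem:swaps}
\begin{enumerate}[label=(\roman*)]
\item If $x$ and $z$ are splits and $s(z)\in G_x$, then $s(x)s(z)$ is a swap.
\item If $g$ is a limit of swaps, then $g^2=1$ and $Q(g)$ is an orthogonal projection. Moreover $Q(g)=I$ only if $g=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Both $s(z)$ and $\tau s(z)$ belong to $G_x$. By \eqref{eq:Q} and \eqref{eq:tensor}, each $\bbE[\,\cdot\,|\,z^\pm]$ is a tensor product $Q^+\otimes Q^-$. Testing on functions of $\Omega^+$ alone, and of $\Omega^-$ alone, shows that $Q^+$ and $Q^-$ are conditional expectations. Hence $z^\pm=(z^\pm\cap x^+)\vee(z^\pm\cap x^-)$. These four intersections are independent and generate. The product $s(x)s(z)$ is the swap of the split whose first member is $(z^-\cap x^+)\vee(z^+\cap x^-)$.

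(ii) The first two properties hold for swaps and pass to the limit. So does the relation $g\tau=\tau g$. If $Q(g)=I$, then $(f\otimes1)\circ g$ has the same norm as its conditional expectation $f\otimes1$, so the two are equal. Conjugating by $\tau$, we see that $g$ also fixes every $1\otimes f$.
\end{proof}

Say that a split $x$ \emph{decomposes} a subgroup $K\subset G$ if $K=(K\cap G_x^+)(K\cap G_x^-)$.

\begin{lem}\label{lem:atom}
Let $K\subset G$ be a non-trivial compact subgroup whose elements are limits of swaps. There is $k\in K\setminus\{1\}$ such that $k\in G_x^+\cup G_x^-$ for every split $x$ that decomposes $K$.
\end{lem}

\begin{proof}
The group $K$ has exponent $2$, so it is abelian and has a continuous character $\gamma$ onto $\{\pm1\}$. Let $(f_j)_{j\geq1}$ be dense in the unit ball of $L^2(\Omega)$. Choose $k$ maximizing the continuous function $\sum_j2^{-j}\|Q(k)f_j\|^2$ on the compact set $\{\gamma=-1\}$.

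If $x$ decomposes $K$, write $k=k^+k^-$ with $k^\pm\in K\cap G_x^\pm$. One of the two terms has character $-1$, say $k^+$. By \eqref{eq:tensor}, $Q(k)=Q(k^-)Q(k^+)$, where $Q(k^-)$ is an orthogonal projection. Maximality forces $Q(k^-)Q(k^+)f_j=Q(k^+)f_j$ for all $j$. Thus $Q^+\otimes Q^-=Q^+\otimes I$, and $Q^-=I$. By Lemma \ref{lem:swaps}, $k^-=1$.
\end{proof}

\subsection{The technical lemma}

\begin{lem}\label{lem:technical}
Let $\bfX$ and $\bfY$ have finite positive entropy, let $\Lambda:\Lat(\bfX)\to\Lat(\bfY)$ be an order isomorphism, and let $\sP$ be a factor with $h(\sP)<h(\bfX)$. There is a morphism $\theta:\sP\to\sP'$ such that $\theta(\N)\subset\N'$ for every factor $\N\subset\sP$.
\end{lem}

Let us first describe the idea. Take an i.i.d.\ process $\xi$ independent of $\sP$. A set $A\in\sP$ can be used as a mask, which reveals $\xi_n$ exactly when $T^nx\in A$. The masked process generates a factor, so $\Lambda$ carries it to $\bfY$. There it becomes a random split of the space $\Omega$ that corresponds to $\xi$. In $\bfX$, the set $A$ is recovered by asking whether the single coordinate $\xi_0$ is revealed. The difficulty is that $\Omega$ comes with no coordinates. To find one, we use coins as masks. The one-time pad property forces their swaps to be distributed on a coset of a compact group, and the element $k$ of Lemma \ref{lem:atom} plays the part of a single coordinate.

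\begin{proof}[Proof of Lemma \ref{lem:technical}]
By Theorems \ref{thm:austin} and \ref{thm:ornstein}, we can choose a marker $E$ with two coins $a,b$, and a non-constant i.i.d.\ process $\xi=(\xi_0\circ T^n)_{n\in\bbZ}$ with values in $\{0,1\}$, such that
$$\sP,\qquad \U:=\gen{E,a,b},\qquad \V:=\sigma(\xi)$$
are independent. Set $\M:=\gen E$ and $\W:=\sP\vee\U$. By Proposition \ref{prop:indep}, the factors $\sP'$, $\U'$ and $\V'$ are independent. Let $(\Omega,\lambda)$ be the probability space of $\bfY/\V'$. We identify the space of $\bfY/(\W'\vee\V')$ with the product of the space of $\bfY/\W'$ and $\Omega$.

\subsubsection*{Step 1: Masks and their splits}

For $A\in\W$, define the factor
$$\N_A:=\W\vee\gen{A\cap\{\xi_0=1\}}.$$
It is generated by $\W$ and by the values $\xi_n$ at the times when $T^nx\in A$. Hence
$$\N_\varnothing=\W,\qquad \N_X=\W\vee\V,\qquad \N_{\bigcup_nA_n}=\bigvee_n\N_{A_n},\qquad \N_A\indep_\W\N_{A^c}.$$
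The first three relations are preserved by $\Lambda$. So is the fourth, by Theorem \ref{thm:thouvenot} and Proposition \ref{prop:indep}.

Since $\W'\subset\N_A'\subset\W'\vee\V'$, the factor $\N_A'$ is described by a $\W'$-measurable family $x_A^+(y)$ of $\sigma$-algebras on $\Omega$. Namely, $x_A^+(y)$ is generated by the sections at $y$ of a countable family generating $\N_A'$, and conditional expectations on $\N_A'$ are computed fiber by fiber. The relations above show that
$$x_A(y):=\big(x_A^+(y),x_A^-(y)\big),\qquad\text{where } x_A^-:=x_{A^c}^+,$$
is a split for almost every $y\in Y$. Put $s_A(y):=s(x_A(y))\in G$. These random elements have the following properties, where each identity holds almost surely for given sets.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} If $A$ belongs to a factor $\sL\subset\W$, then $x_A$ and $s_A$ are $\sL'$-measurable.
\item\label{M2} $x^-_{\bigcap_nA_n}=\bigvee_nx^-_{A_n}$.
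\item\label{M3} $s_{A+B}=s_As_B$. Moreover $s_{AB}\in G^+_{x_A}$ and $s_{A^cB}\in G^-_{x_A}$, so that $s_B\in G_{x_A}$.
\end{enumerate}
For \ref{M1}, set $\N:=\sL\vee\gen{A\cap\{\xi_0=1\}}$. Then $\N_A'=\W'\vee\N'$ and $\N'\subset\sL'\vee\V'$, so the sections depend only on $\sL'$. Property \ref{M2} is the relation on joins. For \ref{M3}, consider the four cells $D$ of the partition generated by $A$ and $B$. Each $x_D^+$ is independent of the join of the three others, and together they generate. They identify $\Omega$ with a product of four spaces, and the swap of a union of cells exchanges the corresponding coordinates.

\subsubsection*{Step 2: A compact group}

Disintegrate $\nu$ over $\M'$ as $\int\nu_m\,dm$. In this step, statements hold for almost every $m$, and $y,\tilde y$ are independent points of law $\nu_m$. Let $\alpha$ and $\beta$ be the laws of $s_a$ and $s_b$ under $\nu_m$. They are probability measures on $G$, and their supports consist of involutions. Set
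$$K_\alpha:=\{g\in G:\alpha g=\alpha\},\qquad K_\beta:=\{g\in G:\beta g=\beta\},$$
where $\alpha g$ is the right translate of $\alpha$. These closed subgroups are compact. Indeed, if $L$ is a compact set with $\beta(L)>1/2$, then $Lg$ meets $L$ for every $g\in K_\beta$, so $K_\beta\subset L^{-1}L$.

Let $\sL:=\sP\vee\gen{E,a}$, and let $C\in\sL$ be a subset of $E$. By \eqref{eq:pad}, both $b$ and $b+C$ are coins over $\sL$. By Proposition \ref{prop:indep} and \ref{M1},
\begin{equation}\label{eq:twoindep}
\text{under }\nu_m,\text{ each of } s_b \text{ and } s_{b+C}=s_bs_C\text{ is independent of }\sL'.
\end{equation}
Since $s_C$ is $\sL'$-measurable, the conditional law of $s_bs_C$ given $\sL'$ is $\beta s_C$. By \eqref{eq:twoindep}, this law is almost surely constant. Therefore
\begin{equation}\label{eq:coset}
s_C(y)s_C(\tilde y)\in K_\beta\quad\text{almost surely.}
\end{equation}
This is the familiar argument by which independence of a sum from its terms characterizes Haar measure.

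Taking $C=a$ gives $(\supp\alpha)(\supp\alpha)\subset K_\beta$. Exchanging the roles of $a$ and $b$ gives $(\supp\beta)(\supp\beta)\subset K_\alpha$. Conversely, if $g\in K_\alpha$ and $u\in\supp\alpha$, then $ug\in\supp\alpha$, so $g=u(ug)\in(\supp\alpha)(\supp\alpha)$. The same holds for $\beta$. All these sets are thus equal to one compact group $K_m$, and
\begin{equation}\label{eq:support}
K_m\text{ is the support of the law of } s_a(y)s_a(\tilde y).
\end{equation}

\emph{The elements of $K_m$ are limits of swaps.} By \ref{M3}, $s_b(y)$ and $s_{a+b}(y)$ belong to $G_{x_a(y)}$. By \eqref{eq:twoindep}, each of them is independent of $x_a$. Hence each of them also belongs almost surely to $G_{x_a(\tilde y)}$, and so does their product $s_a(y)$. By Lemma \ref{lem:swaps}, $s_a(\tilde y)s_a(y)$ is almost surely a swap. We conclude with \eqref{eq:support}.

\emph{The group $K_m$ is non-trivial for a set of $m$ of positive measure.} Otherwise $\alpha$ is a Dirac mass for almost every $m$, so $x_a$ is $\M'$-measurable. Then $\bbE[f\,|\,\N_a']$ is $\M'\vee\V'$-measurable for every $f\in L^2(\V')$. These functions and $\W'$ generate $\N_a'$. Applying $\Lambda^{-1}$, we get
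$$\N_a=\W\vee\big(\N_a\cap(\M\vee\V)\big).$$
Consider a function measurable for both $\N_a$ and $\M\vee\V$. Given the marker sequence, it is a function of $\xi$ which, for almost every value of the coins, depends only on the coordinates revealed by $a$. Replacing $a$ by $E\setminus a$ does not change the law of the coins, so it also depends only on the coordinates revealed by $E\setminus a$. These two sets of coordinates are disjoint, so the function does not depend on $\xi$. We obtain $\N_a=\W$, which is false.

\subsubsection*{Step 3: The masks of $\sP$ decompose the group}

Fix a countable algebra $\sP_0$ generating $\sP$. Fix also a value of $m$ for which $K:=K_m$ is non-trivial, the conclusions of Step 2 hold, and \eqref{eq:coset} and \ref{M3} hold under $\nu_m$ for the countably many sets used below.

Let $w$ and $u$ denote the images of $y$ in $\bfY/\sP'$ and $\bfY/\U'$. Since $\sP'$ is independent of $\U'\supset\M'$, the variables $w$ and $u$ are independent under $\nu_m$, and $w$ has the same law as under $\nu$.

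Take $A\in\sP_0$. By \ref{M1}, $x_A$ is a function of $w$ and $s_a$ is a function of $u$. Apply \eqref{eq:coset} to $C=Aa$: the variable $s_{Aa}$ almost surely takes its values in a single coset $Kg$. The same is true of $s_{A^ca}$. By Fubini's theorem and \ref{M3}, for almost every $(w,u,\tilde u)$,
\begin{align*}
k^+&:=s_{Aa}(w,u)\,s_{Aa}(w,\tilde u)\in K\cap G^+_{x_A(w)},\\
k^-&:=s_{A^ca}(w,u)\,s_{A^ca}(w,\tilde u)\in K\cap G^-_{x_A(w)},
\end{align*}
and $s_a(u)s_a(\tilde u)=k^+k^-$. For almost every $w$, the compact set $(K\cap G^+_{x_A(w)})(K\cap G^-_{x_A(w)})$ therefore contains almost every value of $s_a(u)s_a(\tilde u)$. By \eqref{eq:support}, it equals $K$. That is, $x_A(w)$ decomposes $K$.

Lemma \ref{lem:atom} now gives a fixed element $k\in G\setminus\{1\}$ such that
\begin{equation}\label{eq:k}
\text{for every }A\in\sP_0,\qquad k\in G^+_{x_A(y)}\cup G^-_{x_A(y)}\quad\text{for $\nu$-almost every }y.
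\end{equation}

\subsubsection*{Step 4: Construction of $\theta$}

For every $A\in\sP$, set
$$\theta(A):=\big\{y\in Y:\ k\text{ fixes every set of the $\sigma$-algebra } x_A^-(y)\otimes x_A^-(y)\big\}.$$
By \ref{M1}, $\theta(\N)\subset\N'$ for every factor $\N\subset\sP$. By \ref{M2}, $\theta$ preserves countable intersections, and in particular it is increasing. We have $\theta(X)=Y$, and $\theta(\varnothing)=\varnothing$ because $k\neq1$. So $\theta(A)$ and $\theta(A^c)$ are always disjoint.

Let $\mathscr D$ be the family of the sets $A\in\sP$ such that $\theta(A)\cup\theta(A^c)=Y$. It contains $\sP_0$ by \eqref{eq:k}, and it is closed under complements. It is also closed under countable intersections. Indeed, let $A=\bigcap_nA_n$ with $A_n\in\mathscr D$. A point outside $\theta(A)$ lies outside some $\theta(A_n)$, and so it belongs to $\theta(A_n^c)\subset\theta(A^c)$. Hence $\mathscr D=\sP$, and $\theta$ is a morphism.
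\end{proof}

\subsection{Application of the technical lemma}

The morphism $\theta$ has not been related to $T$ or $S$ so far. The next lemma will do this. It is in the spirit of Rudolph's theorem on the second centralizer of a Bernoulli shift \cite{Rud}.

\begin{lem}\label{lem:rigid}
Let $\bfX$ have positive entropy, and let $\theta:\A\to\A$ be a morphism such that $\theta(\N)\subset\N$ for every factor $\N$. Then $\theta$ is a power of $T$.
\end{lem}

\begin{proof}
Let $\W$ be a factor, and let $\xi$ be a non-constant $\{0,1\}$-valued i.i.d.\ process independent of $\W$. We first show that $\theta$ agrees on $\W$ with a power of $T$.

The $\sigma$-algebra $\sigma(\xi)$ is non-atomic, so it admits no morphism to $\{\varnothing,X\}$. Hence there is a $j$ such that $D:=\theta(\{\xi_j=1\})\in\sigma(\xi)$ is non-trivial. By Kolmogorov's $0$-$1$ law, there is an $i$ such that $D\notin\sigma(\xi_n:n\neq i)$.

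Take $A\in\W$. The set $A\cap\{\xi_j=1\}$ belongs to the factor $\W\vee\gen{A\cap\{\xi_j=1\}}$, hence so does its image $\theta(A)\cap D$. Given $\W$, this factor reveals exactly the values $\xi_{n+j}$ for which $T^nx\in A$. Since $\theta(A)\in\W$, the set $D$ must be a function of these values for almost every $x\in\theta(A)$. So $\xi_i$ is among them, and $T^{i-j}x\in A$. We have proved that $\theta(A)\subset T^{j-i}A$. The same inclusion for $A^c$ gives equality.

By Theorems \ref{thm:austin} and \ref{thm:ornstein}, we can write $\A=\W_0\vee\V_1\vee\V_2$, where the three factors are independent, $h(\W_0)>0$, and each $\V_l$ is generated by a process like $\xi$. So $\theta$ is a power of $T$ on $\W_0\vee\V_1$ and on $\W_0\vee\V_2$. The exponents agree because $T$ is aperiodic on $\W_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
By Proposition \ref{prop:indep}, $0<h(\sP')<h(\bfY)$. Lemma \ref{lem:technical}, applied to $\Lambda$ and to $\Lambda^{-1}$, gives morphisms $\theta:\sP\to\sP'$ and $\tilde\theta:\sP'\to\sP$ such that $\theta(\N)\subset\N'$ and $\tilde\theta(\N')\subset\N$ for every factor $\N\subset\sP$. By Lemma \ref{lem:rigid}, $\tilde\theta\theta$ is a power of $T$ and $\theta\tilde\theta$ is a power of $S$. So $\theta$ is bijective, and $\theta(\N)=\N'$ for every factor $\N\subset\sP$.

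Lemma \ref{lem:rigid} applies again to $\theta^{-1}S\theta$ and $\theta T\theta^{-1}$, which are therefore equal to some $T^i$ and $S^j$. Then $T=T^{ij}$ on $\sP$, so $i=j=\pm1$. Finally, $A\mapsto\nu(\theta A)$ is a $T$-invariant probability measure on $\sP$ that is absolutely continuous with respect to $\mu$. By ergodicity, it equals $\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma \ref{lem:rigid}, two implementations on a factor of positive entropy differ by a power of $T$. This gives the uniqueness in the theorem. It also gives the following extension principle. \emph{If $\W_1\subset\sP$, $h(\W_1)>0$ and $\Lambda$ has an implementation on $\sP$, then every implementation on $\W_1$ extends to exactly one implementation on $\sP$.}

\begin{proof}[The case of finite entropies]
Put $h:=h(\bfX)$. By Theorems \ref{thm:austin} and \ref{thm:ornstein}, there are factors $\W_1\subset\W_2\subset\cdots$ that generate $\A$, with $0<h(\W_1)<h/3$ and $h(\W_n)<h$ for all $n$. Fix an implementation on $\W_1$. For every factor $\sP\supset\W_1$ with $h(\sP)<h$, let $\theta_\sP$ be its extension to $\sP$, which exists by Proposition \ref{prop:local}. By uniqueness, $\theta_\Q$ extends $\theta_\sP$ whenever $\sP\subset\Q$.

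The maps $\theta_{\W_n}$ therefore extend by continuity to a measure preserving morphism $\Theta$ from $\A$ onto $\bigvee_n\W_n'=\A'$. It satisfies $\Theta T=S^{\pm1}\Theta$, the sign being determined on $\W_1$. We must show that $\Theta$ induces $\Lambda$ on all factors.

Let $A$ be a set with $h(\gen A)<h/3$, and put $\sP:=\W_1\vee\gen A$. Choose $A_n\in\W_n$ with $\mu(A+A_n)\to0$. By continuity of entropy, $h(\gen{A_n})<h/3$ for large $n$. Then $\Q_n:=\sP\vee\gen{A_n}$ has entropy less than $h$. The map $\theta_{\Q_n}$ agrees with $\theta_\sP$ on $\sP$ and with $\Theta$ on $\W_1\vee\gen{A_n}$. As it preserves the measure,
$$\nu(\theta_\sP A+\Theta A_n)=\mu(A+A_n)\longrightarrow0 .$$
Hence $\Theta A=\theta_\sP A$, and
$$\Theta\gen A=\gen{\Theta A}=\gen{\theta_\sP A}=\theta_\sP\gen A=\gen A'.$$
Every factor is a join of such factors $\gen A$. Indeed, a non-atomic factor is generated by its sets of small measure, and any other factor is finite and has entropy zero. Since $\Theta$ and $\Lambda$ both preserve joins, they agree on $\Lat(\bfX)$.
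\end{proof}

\begin{proof}[The case where one entropy is infinite]
By Lemma \ref{lem:zero}(ii), both entropies are then infinite. Let $\sP\subset\A$ have finite positive entropy. The map $\Lambda^{-1}$ restricts to an order isomorphism $\Lat(\bfY/\sP')\to\Lat(\bfX/\sP)$, so the same lemma shows that $h(\sP')<\infty$.

The factors $\sP'$ obtained in this way form a directed family that generates $\A'$. So we can choose $\W_1$ such that $\W_1$ and $\W_1'$ both have finite positive entropy. By the first case, $\Lambda$ has an implementation on every factor $\sP\supset\W_1$ of finite entropy. Normalize them so that they agree on $\W_1$. They are then compatible, and every set of $\A$ belongs to one of these factors. Together they define a measure preserving morphism $\Theta$ onto $\A'$ with $\Theta T=S^{\pm1}\Theta$. It induces $\Lambda$ on the factors of finite entropy, and therefore on their joins, that is, on all factors.
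\end{proof}

\section{Consequences and related questions}
\label{sect:consequences}

\subsection{Complete invariants}

Since a Bernoulli shift is isomorphic to its inverse, Theorems \ref{thm:main} and \ref{thm:ornstein} give a lattice form of Ornstein's classification.

\begin{cor}
Two non-trivial Bernoulli shifts have isomorphic lattices of factors if and only if they have the same entropy. No non-Bernoulli ergodic system of positive entropy has the lattice of a Bernoulli shift.
\end{cor}

The case $\bfY=\bfX$ describes the symmetries of the lattice.

\begin{cor}
If $\bfX$ has positive entropy, the group of order automorphisms of $\Lat(\bfX)$ is the quotient of $\{g\in\mathrm{Aut}(X,\mu):gTg^{-1}=T^{\pm1}\}$ by the powers of $T$.
\end{cor}

The self-joinings of $\bfX$ form a semigroup $J(\bfX)$, namely that of the Markov operators on $L^2(\mu)$ commuting with $T$.

\begin{cor}
Two ergodic systems $\bfX$ and $\bfY$ of positive entropy are flip isomorphic if and only if $J(\bfX)$ and $J(\bfY)$ are isomorphic as abstract semigroups.
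\end{cor}

\begin{proof}
The idempotents of $J(\bfX)$ are the conditional expectations $E_\sP$ on factors, and $\sP\subset\Q$ if and only if $E_\sP E_\Q=E_\sP$. So an isomorphism of semigroups yields an order isomorphism of the lattices. The converse follows from $J(\bfY)=J(\bfY^{-1})$.
\end{proof}

\subsection{Weak Pinsker filtrations}

Following \cite{Ben}, a weak Pinsker filtration is an increasing sequence of factors $(\F_n)_{n\le0}$ such that $\F_0=\A$, each $\F_{n+1}$ is relatively Bernoulli over $\F_n$, and $h(\F_n)\to0$ as $n\to-\infty$. By Theorem \ref{thm:main}, the classification of these filtrations is a problem about ordered sets: on systems of positive entropy, two of them are isomorphic up to time reversal exactly when an order isomorphism of the lattices carries one chain onto the other. Moreover, the information can be found arbitrarily far down the filtration.

\begin{cor}\label{cor:filtration}
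Let $\bfX$ and $\bfY$ be ergodic systems of the same finite positive entropy, with weak Pinsker filtrations $\F$ and $\G$. Let $n\le0$ be such that $h(\F_n)=h(\G_n)>0$. Then $\bfX$ and $\bfY$ are flip isomorphic if and only if the ordered sets of the factors contained in $\F_n$ and in $\G_n$ are isomorphic.
\end{cor}

\begin{proof}
There is a Bernoulli shift $\mathbf B$ such that $\bfX\cong(\bfX/\F_n)\otimes\mathbf B$ and $\bfY\cong(\bfY/\G_n)\otimes\mathbf B$. If the ordered sets are isomorphic, then $\bfX/\F_n$ and $\bfY/\G_n$ are flip isomorphic by Theorem \ref{thm:main}. So are $\bfX$ and $\bfY$, because $\mathbf B\cong\mathbf B^{-1}$. The converse follows from Thouvenot's theorem that a Bernoulli shift of finite entropy can be cancelled from an isomorphism between ergodic systems of finite entropy with the weak Pinsker property \cite{Tho08}.
\end{proof}

\begin{rmq}
The factors lying \emph{above} $\F_n$ behave in the opposite way. Suppose that $\A=\W\vee\B$, where $\W$ is non-atomic and $\B$ is Bernoulli and independent of $\W$. An orbit equivalence of $\bfX/\W$ lifts to $\bfX$ by rearranging the i.i.d.\ labels along orbits, and the lift preserves the factors that contain $\W$ (compare \cite{RW}). By Dye's orbit equivalence theorem \cite{Dye59}, the ordered set of these factors is determined by $h(\B)$ alone. This is why property \ref{M1}, which involves factors that do not contain $\W$, is the heart of the proof.
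\end{rmq}

\subsection{Open questions}

Our proof uses positive entropy on both sides, since Lemma \ref{lem:irredundant} says nothing in entropy zero. We have not been able to decide the following.

\begin{quest}
Can a system of entropy zero have the same lattice of factors as a system of positive entropy?
\end{quest}

The involutions of Section \ref{sect:indep} belong to the centralizer of $T$, which Austin's theorem shows to be a very large group. It is natural to ask whether this group is a complete invariant too.

\begin{quest}
If two ergodic systems of positive entropy have isomorphic centralizers, are they flip isomorphic?
\end{quest}

\begin{thebibliography}{99}

\bibitem{Austin} T. Austin, Measure concentration and the weak Pinsker property, \emph{Publ. Math. IHÉS} 128 (2018), 1--119.

\bibitem{Ben} S. Benzoni, Introduction to weak Pinsker filtrations, arXiv:2504.00681.

\bibitem{Dye55} H. A. Dye, On the geometry of projections in certain operator algebras, \emph{Ann. of Math.} 61 (1955), 73--89.

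\bibitem{Dye59} H. A. Dye, On groups of measure preserving transformations I, \emph{Amer. J. Math.} 81 (1959), 119--159.

\bibitem{GK} M. Gerber and P. Kunde, Non-classifiability of Kolmogorov diffeomorphisms up to isomorphism, arXiv:2307.13823.

\bibitem{Kal} S. Kalikow, Non-intersecting splitting $\sigma$-algebras in a non-Bernoulli transformation, \emph{Ergodic Theory Dynam. Systems} 32 (2012), 691--705.

\bibitem{KW} Y. Kifer and B. Weiss, Generating partitions for random transformations, \emph{Ergodic Theory Dynam. Systems} 22 (2002), 1813--1830.

\bibitem{Krieger} W. Krieger, On entropy and generators of measure-preserving transformations, \emph{Trans. Amer. Math. Soc.} 149 (1970), 453--464.

\bibitem{LR} P. Lanthier and T. de la Rue, Classification of backward filtrations and factor filtrations: examples from cellular automata, arXiv:2103.04610.

\bibitem{vN} J. von Neumann, \emph{Continuous Geometry}, Princeton University Press, 1960.

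\bibitem{Orn70a} D. Ornstein, Bernoulli shifts with the same entropy are isomorphic, \emph{Adv. Math.} 4 (1970), 337--352.

\bibitem{Orn70b} D. Ornstein, Two Bernoulli shifts with infinite entropy are isomorphic, \emph{Adv. Math.} 5 (1970), 339--348.

\bibitem{Orn70c} D. Ornstein, Factors of Bernoulli shifts are Bernoulli shifts, \emph{Adv. Math.} 5 (1970), 349--364.

\bibitem{Orn75} D. Ornstein, Factors of Bernoulli shifts, \emph{Israel J. Math.} 21 (1975), 145--153.

\bibitem{OS} D. Ornstein and P. Shields, An uncountable family of K-automorphisms, \emph{Adv. Math.} 10 (1973), 63--88.

\bibitem{Rud} D. Rudolph, The second centralizer of a Bernoulli shift is just its powers, \emph{Israel J. Math.} 29 (1978), 167--178.

\bibitem{RW} D. Rudolph and B. Weiss, Entropy and mixing for amenable group actions, \emph{Ann. of Math.} 151 (2000), 1119--1150.

\bibitem{Seward} B. Seward, Krieger's finite generator theorem for actions of countable groups I, \emph{Invent. Math.} 215 (2019), 265--310.

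\bibitem{ST} M. Smorodinsky and J.-P. Thouvenot, Bernoulli factors that span a transformation, \emph{Israel J. Math.} 32 (1979), 39--43.

\bibitem{Tho75} J.-P. Thouvenot, Quelques propriétés des systèmes dynamiques qui se décomposent en un produit de deux systèmes dont l'un est un schéma de Bernoulli, \emph{Israel J. Math.} 21 (1975), 177--207.

\bibitem{Tho77} J.-P. Thouvenot, On the stability of the weak Pinsker property, \emph{Israel J. Math.} 27 (1977), 150--162.

\bibitem{Tho08} J.-P. Thouvenot, Two facts concerning the transformations which satisfy the weak Pinsker property, \emph{Ergodic Theory Dynam. Systems} 28 (2008), 689--695.

\bibitem{Tsi} B. Tsirelson, Noise as a Boolean algebra of $\sigma$-fields, \emph{Ann. Probab.} 42 (2014), 311--353.

\end{thebibliography}

\end{document}
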